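\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}\def\R{\mathbb{R}}\def\P{\mathbb{P}}
\def\F{\mathcal{F}}\def\En{\mathcal{E}}\def\md{\mathsf{d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\title{Invariance principle and ergodicity of the random Lorentz gas with finite horizon in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lorentz gas describes a point particle reflected by fixed convex scatterers. A long-standing problem is to derive diffusion from it when the scatterers are random and their density is fixed. We solve this problem in every dimension $d\ge2$ for stationary ergodic configurations of separated, uniformly convex scatterers with finite horizon. The rescaled trajectory converges, in probability with respect to the configuration, to a Brownian motion with a deterministic and nondegenerate covariance. We assume no mixing of the configuration, no algebraicity of the scatterers and no bound on the complexity of the singularities. The proof couples two orbits by exchanging their futures, and obtains from this coupling a Poincar\'e inequality that is uniform over all configurations.

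\textbf{Keywords:} Random Lorentz gas, dispersing billiards, invariance principle, coupling, homogenization.
\end{abstract}

\section{Introduction}

The Lorentz gas is a basic mechanical model of transport, used for electrons in solids, neutrons in matter and particles in porous media; see the review \cite{De}. Given a family $\omega=(O_i)$ of disjoint convex bodies in $\R^d$, a point particle moves with unit speed in $Q_\omega=\R^d\setminus\bigcup_iO_i$ according to
\begin{equation}\label{eq:model}
\dot q=v,\quad \dot v=0\quad\text{in }Q_\omega,\qquad v^+=v^--2\,(v^-\cdot n(q))\,n(q)\quad\text{on }\partial Q_\omega ,
\end{equation}
where $n$ is the unit normal pointing out of the scatterer. The only randomness is in $\omega$ and in the initial condition. One expects $q(t)$ to behave like a Brownian motion at large times.

For periodic configurations in the plane this is classical. Sinai \cite{Si} proved ergodicity, and Bunimovich and Sinai \cite{BS} proved the invariance principle under a finite horizon condition; see also \cite{BSC,Yo}. In dimension $d\ge3$ the singularities are much less regular. B\'alint, Chernov, Sz\'asz and T\'oth \cite{BCST} established the local ergodic theorem of Sinai and Chernov \cite{SC} for algebraic scatterers. B\'alint and T\'oth \cite{BT} proved exponential mixing, and with it the central limit theorem, assuming that the complexity of the singularities is subexponential.

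For random configurations, the low density limit leads to the linear Boltzmann equation \cite{Ga,Sp,BBS}. Lutsko and T\'oth \cite{LT} obtained Brownian motion in $d=3$ when the density vanishes and the time diverges together. At fixed density, recurrence and ergodicity were studied in \cite{Le,SLDC}, and local perturbations of a periodic planar gas in \cite{DSV}. Closest to our problem are the work of Aimino and Liverani \cite{AL} on deterministic walks in random environment, and that of Demers and Liverani \cite{DL} on loss of memory in a planar random Lorentz gas with lazy gates. To our knowledge, no invariance principle at fixed density has been published for general stationary configurations.

In this work we prove
\[
\frac{q(nt)-q(0)}{\sqrt n}\ \Longrightarrow\ B_t
\]
for every stationary ergodic configuration with uniform geometry and finite horizon, where $B$ is a nondegenerate Brownian motion. The dimension is arbitrary, so the physical case $d=3$ is included.

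There are two obstacles. The particle returns to scatterers it has already met, so the environment supplies no fresh randomness. Moreover, for $d\ge3$ the usual growth lemma is not available without a complexity assumption. We deal with the first obstacle by a coupling: two orbits that hit the same scatterer exchange their futures. This yields a Poincar\'e inequality for conditional expectations, which plays the role of ellipticity. We deal with the second by a weighted count of itineraries, in which a nearly tangential collision carries a small weight. The connectivity needed in the Poincar\'e inequality comes from showing that certain invariant functions have bounded variation.

Several ingredients are classical. The exchange is a symmetric form of the local product used in Hopf's argument. The monotone forms and the treatment of singularities in Section \ref{sec:const} follow \cite{Si,SC,LW}. Convexity of the length was used for billiards in \cite{BFK}, weighted counts of itineraries appear in \cite{BD}, and the boxes of Section \ref{sec:rec} are a version of the volume lemma of \cite{BR}. Section \ref{sec:proof} uses the resolvent method of Kipnis and Varadhan \cite{KV} with a sector argument as in \cite{Va}; compare the walks with bounded cycles in \cite{DK}.

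Section \ref{sec:main} fixes the notation and states the theorem. Section \ref{sec:dyn} constructs the coupling and proves the Poincar\'e inequality. Section \ref{sec:proof} proves the theorem, and Section \ref{sec:aux} contains the auxiliary lemmas.

\section{Setup and main result}\label{sec:main}

Fix $d\ge2$ and $\kappa\in(0,1)$. Unless indicated otherwise, constants depend only on $d$ and $\kappa$. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if both inequalities hold.

\begin{assumption}\label{ass:geo}
The configuration $\omega=(O_i)$ is a family of compact convex bodies such that:
\begin{enumerate}
\item each $\partial O_i$ is $C^2$, its principal curvatures lie in $[\kappa,1/\kappa]$, and its shape operator is $1/\kappa$-Lipschitz;
\item $\operatorname{dist}(O_i,O_j)\ge\kappa$ for $i\ne j$;
\item every segment of length $1/\kappa$ contains the centre of a ball of radius $\kappa$ that lies in a scatterer.
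\end{enumerate}
\end{assumption}

\begin{assumption}\label{ass:law}
The law $\P$ of $\omega$ is invariant and ergodic under the translations of $\R^d$, and Assumption \ref{ass:geo} holds almost surely.
\end{assumption}

\begin{remark}
Such laws exist in every dimension. On the unit torus, take Poisson points of intensity $r^{-d}$, keep those with no other point within $3r$, and centre balls of radius $r$ at them. A segment of length $1/2$ has of order $1/r$ independent chances, each bounded below, to pass within $r/4$ of a centre. A number of segments polynomial in $1/r$ approximates all of them within $r/4$. Hence, for small $r$, some realization has finite horizon. Extend it periodically, move each ball slightly and independently, and apply a uniform random shift.
\end{remark}

Let $p_i$ be the centroid of $O_i$, and write $i\sim j$ if $|p_i-p_j|\le10/\kappa$. A ball of radius $R\ge1$ contains $O(R^d)$ centroids. Set
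\[
M_i=\{(q,v):q\in\partial O_i,\ |v|=1,\ c:=v\cdot n(q)>0\},\qquad M=\bigsqcup_iM_i,\qquad N_i=\bigcup_{j\sim i}M_j .
\]
The collision map $F$ preserves the measure $d\nu=c\,dq\,dv$, and $\nu(M_i)\asymp1$. For $x\in M$ we write $F^kx=(q_k,v_k)\in M_{i_k}$, $c_k=v_k\cdot n(q_k)$ and $\tau_k=|q_{k+1}-q_k|$. The sequence $(i_k)$ is the \emph{itinerary} of $x$, and $i_{k+1}\sim i_k$. Let $\F_k$ be generated by $(i_t)_{t\le k}$. Conditional expectations are taken with respect to $\nu$, for fixed $\omega$. We put $\nabla f=f\circ F-f$. A function of $(\omega,x)$ is \emph{stationary} if it is unchanged when $\omega$ and $x$ are translated together.

\begin{theorem}\label{thm:1}
Suppose that Assumptions \ref{ass:geo} and \ref{ass:law} hold.
\begin{enumerate}
\item[(i)] Every bounded stationary $F$-invariant function is almost everywhere constant.
\item[(ii)] There is a deterministic positive definite matrix $\Sigma$ with the following property. Let $(P_\omega)$ be any measurable family of absolutely continuous initial laws on $Q_\omega\times\mathbb S^{d-1}$, and let $B$ be the Brownian motion with covariance $\Sigma$. For every bounded continuous $G$ on $C([0,\infty);\R^d)$,
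\[
\int G\Big(\frac{q(n\,\cdot)-q(0)}{\sqrt n}\Big)\,dP_\omega\longrightarrow \E\,G(B)\qquad\text{in $\P$-probability.}
\]
\end{enumerate}
\end{theorem}

As a consequence, a macroscopic cloud of particles obeys the heat equation.

\begin{corollary}\label{cor}
Let $u_0\in C_c(\R^d)$, let $f$ be bounded and Lipschitz, and normalize $dv$ to have mass one. For every $t>0$, as $\varepsilon\to0$,
\[
\varepsilon^d\int_{Q_\omega\times\mathbb S^{d-1}}u_0(\varepsilon q)\,f\big(\varepsilon q(t/\varepsilon^2)\big)\,dq\,dv\longrightarrow\P(0\in Q_\omega)\int u_0(y)\,\E f(y+B_t)\,dy\quad\text{in }L^1(\P).
\]
\end{corollary}

\begin{remark}
We do not claim convergence for almost every $\omega$. Poisson scatterers, which overlap and leave arbitrarily long free flights, are not covered. Randomly shifted periodic configurations satisfying Assumption \ref{ass:geo} are covered.
\end{remark}

\section{The dynamics of the itinerary process}\label{sec:dyn}

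In this section and in Section \ref{sec:aux}, $\omega$ is a fixed configuration satisfying Assumption \ref{ass:geo}. All estimates are uniform in $\omega$.

\subsection{Derivation of the density of orbit segments}

An \emph{orbit} is a finite or infinite sequence of consecutive collisions with no tangential contact on the way. Its flights satisfy $\kappa\le\tau_k\le1/\kappa$. There are $N_*$ and $c_*>0$ such that among any $N_*$ consecutive collisions one has $c_k\ge c_*$. We call such a collision \emph{strong}. Indeed $|v_k-v_{k-1}|=2c_k$, so otherwise a piece of trajectory of length $1/\kappa$ would stay closer than $\kappa$ to a straight segment, contrary to Assumption \ref{ass:geo}(3).

Let $\md_k$ be the minimum of $\kappa/2$ and the distance from the flight $[q_k,q_{k+1}]$ to the scatterers other than $O_{i_k}$ and $O_{i_{k+1}}$. Let $\vartheta\in(0,1)$ be the rate in Lemmas \ref{lem:comp} and \ref{lem:phi}. We define the \emph{clearances}
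\[
z_k=\min(c_k^2,\md_k),\qquad \varrho(x)=\inf_{k\in\mathbb Z}\theta^{-|k|}z_k(x),\qquad \theta=\vartheta^{1/100}.
\]
If $\md_k<\kappa/2$, the distance is attained inside the flight, so the whole line misses a nearby scatterer by $\md_k$. Now $\nu$ is the invariant measure on oriented lines, and the lines within $h$ of tangency to a given scatterer have measure $O(h)$. By invariance of $\nu$,
\begin{equation}\label{eq:small}
\nu\{x\in M_i:z_k<h\}\lesssim(1+|k|)^dh,\qquad \nu\{x\in M_i:\varrho<h\}\lesssim h .
\end{equation}

Let $(i_k)$ be any sequence with $i_{k+1}\sim i_k$ and $i_{k+1}\neq i_k$. A \emph{chain} with this itinerary is a sequence of points $q_k\in O_{i_k}$ whose directions $v_k=(q_{k+1}-q_k)/\tau_k$ satisfy, at every interior index,
\begin{equation}\label{eq:chain}
v_k-v_{k-1}=2c_k\,n(q_k),\qquad c_k\ge0,\qquad c_k=0\text{ unless }q_k\in\partial O_{i_k}.
\end{equation}
This is the optimality condition for the length. Hence chains with prescribed endpoints exist, and a limit gives a chain for every two-sided itinerary. Clearances are defined for chains as for orbits. A two-sided chain with all $z_k>0$ is an orbit. A chain on $[a,b]$ is \emph{reflecting} if its points lie on the boundaries and all its cosines are positive, including $c_a=v_a\cdot n(q_a)$ and $c_b=-v_{b-1}\cdot n(q_b)$. Its flights may cross other scatterers.

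Consider a reflecting chain. Let $P_k$ be the projection onto $v_k^\perp$, and $\mathrm{II}_k$ the second fundamental form at $q_k$. For $a<k<b$ and a tangent vector $\xi_k$ at $q_k$, put
\begin{equation}\label{eq:schur}
\mathsf S^a_k(\xi_k)=\min\Big\{\sum_{t=a}^{k}\frac{|P_t(\xi_{t+1}-\xi_t)|^2}{\tau_t}+2\sum_{t=a+1}^kc_t\,\mathrm{II}_t(\xi_t)\Big\},\qquad
\varphi^a_k=\frac{c_k^2\,\tau_k^{1-d}}{\det\mathsf S^a_k}.
\end{equation}
The minimum is over tangent vectors $\xi_{a+1},\dots,\xi_{k-1}$, with $\xi_a=\xi_{k+1}=0$. The reflecting chains with a given itinerary are parametrized by their endpoints. In these coordinates the measure of the state $(q_t,v_t)$, for any $a\le t<b$, is
\begin{equation}\label{eq:dens}
d\nu=D\,dq_a\,dq_b,\qquad D=c_ac_b\,\tau_a^{1-d}\prod_{a<k<b}\varphi^a_k .
\end{equation}
The computation is in Appendix \ref{app}. For a two-sided orbit we write $\varphi_k=\lim_{a\to-\infty}\varphi_k^a$.

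\subsection{Introduction of the exchanged orbits}

For $x,x'\in M_j$ consider the two itineraries
\[
(\dots,i_{-1}(x),\,j,\,i_1(x'),\dots),\qquad (\dots,i_{-1}(x'),\,j,\,i_1(x),\dots).
\]
Let $\mathcal D_j$ be the set of pairs for which these are the itineraries of points $y,y'\in M_j$, with $\varrho>0$ at all four points $x,x',y,y'$. By Lemma \ref{lem:comp}, $y$ and $y'$ are unique. Thus $\sigma(x,x')=(y,y')$ is an involution of $\mathcal D_j$. It keeps the pasts and exchanges the futures.

\begin{proposition}\label{prop:swap}
There is a function $\pi:M_j^2\to[0,1]$, vanishing outside $\mathcal D_j$, such that:
\begin{enumerate}
\item[(i)] the measure $\Pi_j=\pi\,\nu\otimes\nu$ is invariant under $\sigma$;
\item[(ii)] $\pi(x,x')\ge e^{-C/h}$ if $\varrho\ge h$ at $x,x',y,y'$;
\item[(iii)] $\|\pi-\E[\pi\mid\F_n\otimes\F_n]\|_{L^1(\nu\otimes\nu)}\lesssim\theta^n$.
\end{enumerate}
\end{proposition}

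\begin{proof}
On $\mathcal D_j$ define
\begin{equation}\label{eq:J}
\log\mathcal J=\sum_{k\in\mathbb Z}\log\frac{\varphi_k(y)\varphi_k(y')}{\varphi_k(x)\varphi_k(x')},\qquad \pi=\min(1,\mathcal J).
\end{equation}
On $[k-|k|,k+|k|]$ the itineraries of $y,y'$ agree, in some order, with those of $x,x'$. By Lemma \ref{lem:phi}(iv), the $k$-th term is $O(h^{-1}\vartheta^{|k|/3})$, where $h$ is the least of the four values of $\varrho$. This proves (ii). Clearly $\mathcal J\circ\sigma=1/\mathcal J$.

For (i), let $y_N$ be the chain on $[-N,N]$ with the first exchanged itinerary and with endpoints $q_{-N}(x)$, $q_N(x')$. Define $y'_N$ symmetrically. On the set where both are orbits, let $\sigma_N(x,x')$ be the pair of their states at time $0$. This is an involution which permutes endpoint coordinates. By \eqref{eq:dens}, its Jacobian with respect to $\nu\otimes\nu$ is
\[
\mathcal J_N=\frac{D(y_N)D(y'_N)}{D(x)D(x')} .
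\]

Fix $(x,x')\in\mathcal D_j$. Apply Lemma \ref{lem:comp} first to the endpoints of $y_N$ and then to its interior. This shows that $y_N$ is within $O_h(\vartheta^{N/3})$ of $y$ on $[-N,N]$, where $y$ has clearances at least $h\theta^N$. By \eqref{eq:crit}, $y_N$ is an orbit for large $N$, and $D(y_N)/D(y)\to1$ by Lemma \ref{lem:phi}(iii). The same holds for $y'_N$. Lemma \ref{lem:phi}(iv) and dominated convergence now give $\mathcal J_N\to\mathcal J$; the endpoint factors in \eqref{eq:dens} cancel in the limit. Also $\sigma_N\to\sigma$.

By Fatou's lemma, $\int_{\mathcal D_j}f\circ\sigma\,\mathcal J\,d\nu^{\otimes2}\le\int f\,d\nu^{\otimes2}$ for continuous $f\ge0$. Thus $\sigma_*(\mathcal J\nu^{\otimes2})\le\nu^{\otimes2}$ on $\mathcal D_j$. Applying $\sigma_*$ gives $\mathcal J\nu^{\otimes2}\le\sigma_*\nu^{\otimes2}$, while $\mathcal J\circ\sigma=1/\mathcal J$ turns the same inequality into $\sigma_*\nu^{\otimes2}\le\mathcal J\nu^{\otimes2}$. So equality holds, and (i) follows.

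For (iii), we may take $n$ large. Suppose that $(x,x')\in\mathcal D_j$ has all four values of $\varrho$ at least $\theta^n$. Suppose that $\tilde x,\tilde x'$ have the same itineraries as $x,x'$ up to time $n$, and that $\varrho(\tilde x),\varrho(\tilde x')\ge\theta^n$. The chain $\tilde y$ with the first exchanged itinerary agrees in itinerary with $y$ on $(-\infty,n]$ and with $\tilde x'$ on $[0,\infty)$. Apply Lemma \ref{lem:glue}(i) with $\ell\ge(n+|k|)/3$, comparing with $y$ for $k\le n/2$ and with $\tilde x'$ for $k>n/2$. It shows that $\tilde y$ is an orbit with $\varrho\ge\theta^n/4$, and likewise $\tilde y'$.

In \eqref{eq:J}, compare the terms with $|k|\le n/2$ by Lemma \ref{lem:phi}(iv) with $\ell=\lfloor n/2\rfloor$, and bound the other terms as before. This gives
\[
|\log\mathcal J(x,x')-\log\mathcal J(\tilde x,\tilde x')|\lesssim n\theta^{-2n}\vartheta^{n/4}+\theta^{-n}\vartheta^{n/6}\lesssim\theta^n .
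\]
Now let $(\tilde x,\tilde x')$ be a conditionally independent copy of $(x,x')$ given $\F_n\otimes\F_n$. The norm in (iii) is at most twice the integral of $(\pi(x,x')-\pi(\tilde x,\tilde x'))_+$. The pairs violating our suppositions contribute $O(\theta^n)$ by \eqref{eq:small}; for $y$ and $y'$ we use (i). This proves (iii).
\end{proof}

\subsection{The oscillation of conditional expectations}

We now prove the Poincar\'e inequality. Besides the coupling, it uses Lemmas \ref{lem:rec} and \ref{lem:const}.

\begin{proposition}\label{prop:poin}
Let $\Psi$ be a function of $(i_k)_{k\ge0}$ which is bounded on each $M_i$ and satisfies
\begin{equation}\label{eq:adm}
\Psi=u(i_0)+s(i_0)\,\Psi\circ F,\qquad 0\le s\le1 .
\end{equation}
Let $\Phi=\E[\Psi\mid\F_0]$, and let $H_i$ be the smallest median of $\Phi$ on $N_i$. There is $\alpha>0$ such that
\begin{equation}\label{eq:poin}
\|\Phi-H_i\|_{L^{5/4}(N_i)}+\max_{j\sim i}|H_i-H_j|\lesssim\En_i:=\sum_je^{-\alpha|p_i-p_j|}\|\nabla\Phi\|_{L^2(M_j)} .
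\end{equation}
\end{proposition}

\begin{proof}
The exponent $\alpha$ is decreased finitely many times below.

\emph{Step 1: exchanged pairs.} Let $m=\nabla\Phi-\E[\nabla\Phi\mid\F_0]$, so that $\|m\|_{L^2(M_j)}\le\|\nabla\Phi\|_{L^2(M_j)}$. By \eqref{eq:adm} and induction,
\[
\Delta_k:=\E[\Psi\mid\F_{k+1}]-\E[\Psi\mid\F_k]=s(i_0)\cdots s(i_k)\,m\circ F^k,\qquad \Psi-\Phi=\sum_{k\ge0}\Delta_k .
\]
Write $\delta f=f(x)-f(x')$. Set $g=\operatorname{sign}(\delta\Phi)|\delta\Phi|^{1/2}$ and $I_j=\int|\delta\Phi|^{3/2}d\Pi_j$. The exchange preserves $g$ and changes the sign of $\delta\Psi$, so $\int g\,\delta\Psi\,d\Pi_j=0$. With $\pi_k=\E[\pi\mid\F_k\otimes\F_k]$, the martingale property gives
\[
I_j=-\sum_{k\ge0}\int(\pi-\pi_k)\,g\,\delta\Delta_k\,d\nu^{\otimes2}.
\]
Since $g$ depends only on the pasts, $\int|\pi-\pi_k|\,|g|^3\le2I_j$. By H\"older's inequality, the $k$-th term is at most $CI_j^{1/3}\|\pi-\pi_k\|_{L^1}^{1/6}\|m\circ F^k\|_{L^2(M_j)}$. The set $F^kM_j$ lies within distance $C(1+k)$ of $p_j$. So Proposition \ref{prop:swap}(iii) yields
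\begin{equation}\label{eq:step1}
I_j^{2/3}\lesssim\En_j .
\end{equation}

\emph{Step 2: the good set.} Let $G^*$ and $\eta_0$ be as in Lemma \ref{lem:rec}, and fix a small $\varepsilon$. Apply Lemma \ref{lem:const} to $\min(1,(\Phi-H_i)_\pm/\Lambda)$, where $\Lambda=C_\varepsilon\En_i$. (If $\En_i=0$, take any $\Lambda>0$ and let it decrease to $0$.) The hypothesis holds by \eqref{eq:step1}, and each of the two functions vanishes on half of $N_i$. Hence
\[
\nu\{x\in N_i:|\Phi-H_i|>\Lambda\}\lesssim\varepsilon .
\]
Choose $\varepsilon$ so that this measure is less than $\frac12\min(\eta_0,\inf_j\nu(M_j))$.

If $j\sim i$, some point of $M_i\subset N_i\cap N_j$ satisfies the bounds for both $i$ and $j$. Therefore $|H_i-H_j|\lesssim\En_i$. Next, each piece of $G^*\cap M_i$ contains a set of measure at least $\eta_0/2$ on which $|\Phi-H_i|\le\Lambda$, and $\pi\ge\eta_0$ on the square of the piece. Averaging over $x'$ in this set and using \eqref{eq:step1}, we get
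\[
\|\Phi-H_i\|_{L^{3/2}(G^*\cap M_i)}\lesssim\En_i .
\]

\emph{Step 3: the remaining points.} Let $T(x)$ be the first $t\ge0$ with $F^tx\in G^*$. On $M_i\cap\{T=n\}$,
\[
|\Phi-H_i|\le\sum_{k<n}|\nabla\Phi|\circ F^k+|\Phi\circ F^n-H_{i_n}|+|H_{i_n}-H_i| .
\]
By Step 2, the $L^{3/2}$ norm of the right side on this set is at most $C(1+n)\sum_{|p_j-p_i|\le C(1+n)}\En_j$. The set has measure $O(e^{-\alpha_0n})$ by Lemma \ref{lem:rec}. H\"older's inequality and summation over $n$ give $\|\Phi-H_i\|_{L^{5/4}(M_i)}\lesssim\En_i$. Together with the bound on $H_i-H_j$, this is \eqref{eq:poin}.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:proof}

The proof has three parts. We first prove ergodicity and construct an approximate martingale. We then show that its increments converge. Finally we make the approximation uniform in time.

For a stationary family $(u_i)$ put $[u]=Z^{-1}\E\sum_{p_i\in[0,1)^d}u_i$, with $Z$ chosen so that $[\nu(M_i)]=1$. For a stationary function $f$ put $\langle f\rangle=[\int_{M_i}f\,d\nu]$ and $\|f\|^2=\langle f^2\rangle$. We identify $(u_i)$ with the function $u_{i_0}$. For edge fields we write
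\[
(J,J')=\Big[\sum_{j\sim i}J(i,j)J'(i,j)\Big],\qquad du(i,j)=u_j-u_i .
\]
Translation invariance gives the mass transport identity $[\sum_jT(i,j)]=[\sum_jT(j,i)]$ for stationary $T$. It has three consequences. The probability $\langle\cdot\rangle$ is $F$-invariant. Convolution with $e^{-\alpha|p_i-p_j|}$ is bounded on stationary square integrable families. For antisymmetric $J$,
\begin{equation}\label{eq:parts}
\Big[u_i\sum_jJ(i,j)\Big]=-\tfrac12(J,du).
\end{equation}

\subsection{Derivation of the approximate martingale}

Let $f$ be stationary and invariant, with $0\le f\le1$. The itinerary determines the orbit, so $f$ is a limit in $L^2$ of stationary functions $f_N$ of $\omega$ and $(i_k)_{|k|\le N}$. It is then also the limit of $f_N\circ F^{N}$ and of $f_N\circ F^{-N}$. Thus, for almost every $\omega$, $f$ agrees almost everywhere with a function of the future and with a function of the past. By Proposition \ref{prop:swap}(i), $f(x)=f(y)=f(x')$ for $\Pi_j$-almost every pair. Lemma \ref{lem:const} shows that $f(\omega,\cdot)$ is constant on each $N_i$, hence on $M$. The constant is translation invariant, so it is deterministic. This proves part (i).

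Next we record a flux identity. Let $\Phi$ be as in Proposition \ref{prop:poin}, and suppose that it differs from a bounded stationary function by a linear function of $p_{i_0}$. Put $M_{ij}=M_i\cap F^{-1}M_j$ and
\[
J(i,j)=\int_{M_{ij}}\Phi\circ F\,d\nu-\int_{M_{ji}}\Phi\circ F\,d\nu .
\]
Time reversal gives $\nu(M_{ij})=\nu(M_{ji})$. So $J$ does not change when a constant is subtracted from $\Phi$. It is therefore stationary, and $|J(i,j)|\lesssim\En_i$ by \eqref{eq:poin}. Moreover $\int_{M_i}\nabla\Phi\,d\nu=\sum_jJ(i,j)$. By \eqref{eq:parts}, for every bounded stationary family $(u_i)$,
\begin{equation}\label{eq:flux}
\langle u\,\nabla\Phi\rangle=-\tfrac12(J,du),\qquad (J,J)\lesssim\|\En\|^2\lesssim\|\nabla\Phi\|^2 .
\end{equation}

Fix a unit vector $e$ and put $\psi=e\cdot(p_{i_1}-p_{i_0})$. For $0<\lambda\le1$ define
\[
\Psi_\lambda=\sum_{k\ge0}\frac{\lambda\,e\cdot p_{i_k}}{(1+\lambda)^{k+1}},\qquad \Phi_\lambda=\E[\Psi_\lambda\mid\F_0]=e\cdot p_{i_0}+\chi_\lambda .
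\]
The function $\chi_\lambda$ is stationary and $|\chi_\lambda|\lesssim1/\lambda$. Since $(1+\lambda)\Psi_\lambda=\lambda\,e\cdot p_{i_0}+\Psi_\lambda\circ F$, Proposition \ref{prop:poin} applies, and
\begin{equation}\label{eq:res}
\nabla\Phi_\lambda=\psi+\nabla\chi_\lambda=m_\lambda+\lambda\chi_\lambda,\qquad\E[m_\lambda\mid\F_0]=0 .
\end{equation}
Write the medians as $H_{\lambda,i}=e\cdot p_i+\hat H_{\lambda,i}$, so that $\hat H_\lambda$ is stationary. Multiplying \eqref{eq:res} by $\chi_\lambda$ gives
\begin{equation}\label{eq:energy}
\tfrac12\|\nabla\chi_\lambda\|^2+\lambda\|\chi_\lambda\|^2=\langle\psi\chi_\lambda\rangle=\langle\psi(\chi_\lambda-\hat H_\lambda)\rangle+\langle\psi\hat H_\lambda\rangle .
\end{equation}
The last term has the form \eqref{eq:parts}, with the bounded antisymmetric field $\nu(M_{ij})\,e\cdot(p_j-p_i)$. By \eqref{eq:poin}, the right side of \eqref{eq:energy} is $O(1+\|\nabla\chi_\lambda\|)$. Denote by $J_\lambda$ the flux of $\Phi_\lambda$. We conclude that
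\begin{equation}\label{eq:bounds}
\|\nabla\chi_\lambda\|+\lambda\|\chi_\lambda\|^2+\langle|\chi_\lambda-\hat H_\lambda|^{5/4}\rangle+(d\hat H_\lambda,d\hat H_\lambda)+(J_\lambda,J_\lambda)\lesssim1 .
\end{equation}

\subsection{Convergence of the martingale increments}

\begin{lemma}\label{lem:conv}
As $\lambda\to0$, we have $\lambda\|\chi_\lambda\|^2\to0$, and $\nabla\Phi_\lambda$ and $m_\lambda$ converge in $L^2$ to the same limit $m$. Moreover $m\neq0$.
\end{lemma}

\begin{proof}
Invariance gives $\langle\nabla\chi_\lambda\nabla\chi_\mu\rangle=-\langle\chi_\mu\nabla\chi_\lambda\rangle-\langle\chi_\lambda\nabla\chi_\mu\rangle$. Together with \eqref{eq:res} and \eqref{eq:energy}, this yields
\begin{equation}\label{eq:cauchy}
\|\nabla\chi_\lambda-\nabla\chi_\mu\|^2+2\lambda\|\chi_\lambda\|^2+2\mu\|\chi_\mu\|^2=2(\lambda+\mu)\langle\chi_\lambda\chi_\mu\rangle .
\end{equation}
Take any two null sequences of values of $\lambda$ and $\mu$. By \eqref{eq:bounds} we may pass to subsequences along which $d\hat H_\lambda\rightharpoonup\Gamma$ and $J_\mu\rightharpoonup J$ weakly. We let first $\lambda\to0$ and then $\mu\to0$.

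For fixed $\mu$, $\lambda\langle\chi_\lambda\chi_\mu\rangle\to0$. By \eqref{eq:res} and \eqref{eq:flux},
\[
\mu\langle\chi_\mu\chi_\lambda\rangle=\langle\mu\chi_\mu(\chi_\lambda-\hat H_\lambda)\rangle-\tfrac12(J_\mu,d\hat H_\lambda).
\]
The function $\mu\chi_\mu$ is bounded and tends to $0$ in $L^2$, hence in $L^5$. So the first term tends to $0$ as $\mu\to0$, uniformly in $\lambda$. The iterated limit of the second term is $-\frac12(J,\Gamma)$. For fixed $\lambda$, however,
\[
(J,d\hat H_\lambda)=\lim_\mu(J_\mu,d\hat H_\lambda)=-2\lim_\mu\langle\mu\chi_\mu\hat H_\lambda\rangle=0 ,
\]
so $(J,\Gamma)=0$. Thus the iterated upper limit of \eqref{eq:cauchy} is $0$. The two subsequences therefore converge strongly to the same limit, and $\lambda\|\chi_\lambda\|^2\to0$ along them. As the sequences were arbitrary, the first assertion follows.

Suppose that $m=0$. Then $\|\En\|\to0$ as $\lambda\to0$. For $y\in\R^d$ let $i(y)$ label the nearest centroid, with ties broken lexicographically. The field $H_{\lambda,i(y)}-e\cdot y$ is bounded and stationary, so $\E(H_{\lambda,i(e)}-H_{\lambda,i(0)})=1$. But $i(e)\sim i(0)$, so \eqref{eq:poin} bounds this expectation by $C\|\En\|$. This is a contradiction.
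\end{proof}

The limit $m$ is linear in $e$, is $\F_1$-measurable, and satisfies $\E[m\mid\F_0]=0$. Regard it as a vector, and put $\Sigma_0=\langle m\otimes m\rangle$. This matrix is positive definite by Lemma \ref{lem:conv}.

Let $\mathsf M_k=\sum_{t<k}m\circ F^t$. By part (i) and Birkhoff's theorem, almost everywhere, the averaged conditional covariances converge to $\Sigma_0$ and the conditional Lindeberg condition holds. The martingale invariance principle \cite{DR} states that these two properties imply convergence to Brownian motion. For almost every $\omega$ it applies under any probability whose density with respect to $\nu$ is bounded and depends on finitely many $i_k$, because the later increments keep their conditional laws. Such densities are dense in $L^1$. Hence, for almost every $\omega$ and every probability absolutely continuous with respect to $\nu$,
\begin{equation}\label{eq:fclt}
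n^{-1/2}\,\mathsf M_{\lfloor n\,\cdot\rfloor}\ \text{converges in law to the Brownian motion with covariance }\Sigma_0 .
\end{equation}

\subsection{Improvement to a uniform approximation}

We return to a fixed direction $e$. We claim that, in $\langle\cdot\rangle$-probability,
\begin{equation}\label{eq:unif}
\max_{k\le n}|S_k-\mathsf M_k|=o(\sqrt n),\qquad S_k=e\cdot(p_{i_k}-p_{i_0}).
\end{equation}
Take $\lambda=1/n$. By \eqref{eq:res},
\begin{equation}\label{eq:decomp}
S_k-\mathsf M_k=\chi_\lambda-\chi_\lambda\circ F^k+\sum_{t<k}(m_\lambda-m+\lambda\chi_\lambda)\circ F^t .
\end{equation}
By Doob's inequality and Lemma \ref{lem:conv}, the maximum of the last sum over $k\le2n$ is $o(\sqrt n)$ in $L^2$. It remains to bound $\max_{k\le n}|\chi_\lambda\circ F^k|$.

We first prove a hitting estimate. Let $\mathcal B$ be a stationary set of scatterers, and $T_{\mathcal B}$ the first $k\ge0$ with $i_k\in\mathcal B$. Let $(f_i)$ be bounded and stationary, with $f=1$ on $\mathcal B$. Then
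\begin{equation}\label{eq:hit}
\langle\mathbf 1_{T_{\mathcal B}\le2n}\rangle\lesssim\|f\|^2+n\,(df,df).
\end{equation}
Indeed, $\Psi=(1+\lambda)^{-T_{\mathcal B}}$ satisfies \eqref{eq:adm}. For $\Phi=\E[\Psi\mid\F_0]$, the function $\lambda\Phi-\E[\nabla\Phi\mid\F_0]$ vanishes off $\mathcal B$, while $\Phi=f=1$ on $\mathcal B$. Testing it against $1$, $\Phi$ and $f$ gives
\[
\lambda\langle\Phi\rangle=\lambda\|\Phi\|^2+\tfrac12\|\nabla\Phi\|^2=\lambda\langle\Phi f\rangle+\tfrac12(J,df).
\]
By \eqref{eq:flux} and the Cauchy--Schwarz inequality, $\lambda\langle\Phi\rangle\lesssim\lambda\|f\|^2+(df,df)$. Since $\mathbf 1_{T_{\mathcal B}\le2n}\le e^2\Psi$, we obtain \eqref{eq:hit}.

Fix $\varepsilon>0$ and put $A=\varepsilon\sqrt n$. Choose
\[
\mathcal B=\{i:|\hat H_{\lambda,i}|\ge2A\},\qquad f=\min\big(1,(|\hat H_\lambda|/A-1)_+\big),
\]
and let $\En$ now refer to $\Phi_\lambda$. By \eqref{eq:poin} and Lemma \ref{lem:conv}, $\|\hat H_\lambda\|\lesssim\|\chi_\lambda\|+\|\En\|=o(\sqrt n)$. So $\|f\|\to0$. Also
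\[
n\,|df(i,j)|^2\lesssim\varepsilon^{-2}(1+\En_i)^2\,\mathbf 1\{\max(|\hat H_{\lambda,i}|,|\hat H_{\lambda,j}|)>A\}.
\]
The indicator tends to $0$ in probability. The family $\En$ converges in $L^2$, because $\nabla\Phi_\lambda$ does. Hence $n(df,df)\to0$. By \eqref{eq:hit}, with probability tending to one, $|\hat H_{\lambda,i_k}|<2A$ for all $k\le2n$.

By \eqref{eq:bounds}, the expected number of $k\le2n$ with $|\chi_\lambda-\hat H_\lambda|\circ F^k>A$ is $O_\varepsilon(n^{3/8})$. So, with probability tending to one, every $k\le n$ admits $k'\in[k,k+n^{2/5}]$ with $|\chi_\lambda\circ F^{k'}|\le3A$. Now $|S_{k'}-S_k|\lesssim n^{2/5}$. By \eqref{eq:fclt}, $\mathsf M_{k'}-\mathsf M_k=o(\sqrt n)$ in probability, uniformly in such $k,k'$. Subtracting \eqref{eq:decomp} at $k$ and $k'$ gives $\max_{k\le n}|\chi_\lambda\circ F^k|\le3A+o(\sqrt n)$. This proves \eqref{eq:unif}.

Under $P_\omega$, the state after the first collision has a law absolutely continuous with respect to $\nu$. Therefore \eqref{eq:fclt} holds under this law, and \eqref{eq:unif} holds in probability under $\P(d\omega)P_\omega$. By part (i), the time of the $k$-th collision is $(\langle\tau_0\rangle+o(1))k$ almost surely. During the $k$-th flight, $q(t)-p_{i_k}$ is bounded. Part (ii) follows with $\Sigma=\Sigma_0/\langle\tau_0\rangle$. \qed

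\begin{proof}[Proof of Corollary \ref{cor}]
Split $\R^d$ into unit cubes. Apply the theorem with $P_\omega$ uniform on the free part of one cube, whenever that part has positive volume. Weak convergence is uniform over the translates of $f$. By stationarity, the expected error is then $o(1)$ for each of the $O(\varepsilon^{-d})$ relevant cubes, uniformly. The ergodic theorem for $\mathbf 1_{Q_\omega}$ finishes the proof.
\end{proof}

\section{Auxiliary lemmas}\label{sec:aux}

Sections \ref{sec:comp} and \ref{sec:phi} contain the geometric estimates behind Proposition \ref{prop:swap}. Sections \ref{sec:rec} and \ref{sec:const} prove the two lemmas used in Proposition \ref{prop:poin}.

\subsection{Comparison bounds}\label{sec:comp}

When an orbit $x$ is compared with a chain $y$, the symbol $\Delta$ denotes the difference between them. The quantities $c_k,\md_k,z_k,P_k$ refer to $x$, and primes refer to $y$.

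\begin{lemma}\label{lem:comp}
There is $\vartheta\in(0,1)$ with the following property. If an orbit $x$ and a chain $y$ have the same itinerary on $[a,b]$, and $r=\max(|\Delta q_a|,|\Delta q_b|)$, then
\[
|\Delta v_k|^2+c_k|\Delta q_k|^2\lesssim r\big(\vartheta^{2(k-a)}+\vartheta^{2(b-k)}\big),\qquad a\le k<b .
\]
In particular, an orbit is determined by its itinerary and its endpoints, and a two-sided orbit by its itinerary alone.
\end{lemma}

\begin{proof}
The curvature bound gives $(q-q')\cdot n(q)\ge\frac\kappa2|q-q'|^2$ for $q\in\partial O_i$ and $q'\in O_i$. By \eqref{eq:chain} and a direct computation,
\begin{equation}\label{eq:mono}
\Delta q_k\cdot(\Delta v_k-\Delta v_{k-1})\ge\kappa c_k|\Delta q_k|^2,\qquad
(\Delta q_{k+1}-\Delta q_k)\cdot\Delta v_k=\tfrac12(\tau_k+\tau_k')|\Delta v_k|^2 .
\end{equation}
Put $A_k=\Delta q_k\cdot\Delta v_k$ for $k<b$, and $A_b=\Delta q_b\cdot\Delta v_{b-1}$. Then, for $a<k<b$,
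\begin{equation}\label{eq:ek}
A_k-A_{k-1}\gtrsim e_k^2:=|\Delta v_{k-1}|^2+c_k|\Delta q_k|^2,
\end{equation}
and $A_b-A_{b-1}\gtrsim|\Delta v_{b-1}|^2$. At a strong collision, \eqref{eq:mono} also gives $|A_{k-1}|\lesssim e_k^2$. Hence $A_k\ge A_{k-1}+\delta|A_{k-1}|$ there, for a constant $\delta>0$. Since $A$ is nondecreasing and a strong collision occurs every $N_*$ steps,
\begin{equation}\label{eq:Ak}
-C\vartheta^{2(k-a)}|A_a|\le A_k\le C\vartheta^{2(b-k)}|A_b| .
\end{equation}
Finally $|A_a|,|A_b|\le2r$, and we conclude by \eqref{eq:ek}.
\end{proof}

We will use the following two criteria:
\begin{equation}\label{eq:crit}
\begin{aligned}
|\Delta v_{k-1}|+|\Delta v_k|\le c_k&\ \Longrightarrow\ c_k'\ge c_k/2,\\
\max_{t=k,k+1}|\Delta q_t|\le\kappa/4\ \text{ and }\ \max_{t=k,k+1}|P_k\Delta q_t|\le\md_k/2&\ \Longrightarrow\ \md_k'\ge\md_k/2 .
\end{aligned}
\end{equation}
The first follows from $2c_k=|v_k-v_{k-1}|$. For the second, the flight of $y$ lies within $\md_k/2$ of the flight of $x$ extended by $\kappa/4$ at each end. The two extensions are at distance at least $3\kappa/4$ from all other scatterers.

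\begin{lemma}\label{lem:glue}
\begin{enumerate}
\item[(i)] There is $\delta_0>0$ with the following property. If an orbit $x$ and a chain $y$ have the same itinerary on $[k-\ell,k+\ell]$, with $\ell\ge2$ and $\vartheta^\ell\le\delta_0\min(z_k,z_{k+1})^2$, then $z_k(y)\ge z_k(x)/4$.
\item[(ii)] For $\gamma>0$ there is $C_\gamma$ with the following property. Let $x,x'\in M_j$ both satisfy $c_0\ge\gamma$ and $\varrho\ge C_\gamma r$, and let $|x-x'|\le r$. Then $(x,x')\in\mathcal D_j$, and $\varrho\ge C_\gamma r/4$ at $y$ and $y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{lem:comp} and \eqref{eq:crit}.

For (ii), let $y$ be a chain with the past of $x$ and the future of $x'$. Let $(q,v)$, $(q',v')$ and $(\bar q,\bar v)$ be the states of $x$, $x'$ and $y$ at time $0$. Define $A_k^-$ by comparing $y$ with $x$ for $k\le0$, and $A_k^+$ by comparing $y$ with $x'$ for $k\ge0$. Here we take $A_0^-=(q-\bar q)\cdot(v-\bar v)$. Then \eqref{eq:ek} holds also at $k=0$, since $x$ and $y$ both satisfy \eqref{eq:chain} on $O_j$.

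Sending the far endpoints to infinity in \eqref{eq:Ak} gives $A^-_k\ge0\ge A^+_k$. It also gives $e_k^2\lesssim\vartheta^{2|k|}E$ on both sides, where
\[
E=A_0^--A_0^+=(q-\bar q)\cdot(v-v')+(q-q')\cdot(v'-\bar v).
\]
In particular $\gamma|q-\bar q|^2+|v'-\bar v|^2\lesssim E$. So $E\lesssim r\sqrt{E/\gamma}$, and $e_k\lesssim_\gamma r\vartheta^{|k|}$.

The transverse displacement $|P_k\Delta q_k|$ changes by $O(|\Delta v_k|)$ along a flight and by $O(c_k|\Delta q_k|)$ at a collision. At a strong collision it is $O(e_k)$. Hence it is $O_\gamma(r\vartheta^{|k|})$ everywhere. Also $|\Delta q_k|\le e_kc_k^{-1/2}$. For $C_\gamma$ large, \eqref{eq:crit} gives $z_k(y)\ge\frac14\min(z_k(x),z_k(x'))$ for every $k$. The same argument applies to $y'$.
\end{proof}

\subsection{Estimates of the density}\label{sec:phi}

\begin{lemma}\label{lem:phi}
After increasing $\vartheta<1$ if necessary, the following hold.
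\begin{enumerate}
\item[(i)] $\varphi^a_k\asymp c_k$ for every reflecting chain.
\item[(ii)] For an orbit and $a<a'<k$, we have $|\log\varphi^a_k-\log\varphi^{a'}_k|\lesssim\vartheta^{2(k-a')}$.
\item[(iii)] Let two reflecting chains have the same itinerary on $[a,k+1]$, cosines at least $\gamma$, and $\max_t|\Delta q_t|\le r$. Then $|\Delta\log\varphi^a_k|\lesssim r/\gamma$.
\item[(iv)] Let two two-sided orbits have $\varrho\ge h$ and the same itinerary on $[k-\ell,k+\ell]$. Then $|\Delta\log\varphi^a_k|\lesssim h^{-1}\theta^{-|k|-\ell}\vartheta^{\ell/2}$ for every $-\infty\le a<k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a tangent vector $\xi$ at $q_k$ we have $|P_{k-1}\xi|=|P_k\xi|$. Hence $\mathsf S^a_k(\xi)\asymp c_k|\xi|^2+|P_k\xi|^2$. The form $|P_k\xi|^2$ has eigenvalues $c_k^2,1,\dots,1$, so $\det\mathsf S^a_k\asymp c_k$.

(ii) Let $(\xi_t)$ be the minimizer in \eqref{eq:schur}. Let $E_t$ be the sum of its terms for the flights before time $t$ and the collisions up to time $t$. Suppose that $t<k$ is strong, and replace $\xi_s$ by $0$ for all $s\le t$. This removes $E_t$, and it increases the term of flight $t$ by at most $C(E_{t+1}-E_{t-1})$. Minimality gives $E_t\lesssim E_{t+1}-E_{t-1}$, and iteration gives $E_t\lesssim\vartheta^{2(k-t)}\mathsf S^a_k(\xi_k)$.

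Make the same replacement at the first strong time $t\ge a'$. The result is admissible for $\mathsf S^{a'}_k$, so
\[
\mathsf S^a_k\le\mathsf S^{a'}_k\le(1+C\vartheta^{2(k-a')})\,\mathsf S^a_k .
\]
If $k-a'\le N_*+1$, use (i) instead.

(iii) Extend the form in \eqref{eq:schur} to vectors $\xi_t\in\R^d$, by applying it to their tangential parts and adding $\sum_t|\xi_t\cdot n(q_t)|^2$. This does not change $\det\mathsf S^a_k$. The two extended forms are block tridiagonal, differ by $O(r)$ in operator norm, and are bounded below by a multiple of $\gamma$. Each is therefore at most $1+Cr/\gamma$ times the other. The same is true of their partial minima.

(iv) All relevant cosines are at least $\gamma=(h\theta^{|k|+\ell+1})^{1/2}$. For $\ell\le2$ use (i). Otherwise use (ii) to replace $a$ by $\max(a,k-\lceil\ell/2\rceil)$. Then apply (iii), with $r\lesssim\vartheta^{\ell/2}\gamma^{-1/2}$ from Lemma \ref{lem:comp}.
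\end{proof}

\subsection{Estimates of the return times}\label{sec:rec}

\begin{lemma}\label{lem:rec}
There are constants $\eta_0,\alpha_0>0$ and a set $G^*\subset M$ with the following properties. Each $G^*\cap M_i$ is a disjoint union of pieces of measure at least $\eta_0$, and $\pi\ge\eta_0$ on the square of each piece. Moreover
\[
\nu\{x\in M_i:F^tx\notin G^*\text{ for }0\le t<n\}\lesssim e^{-\alpha_0n}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: weights.} For a set $\mathcal S$ of orbits on $[a,b]$, define
\[
W(\mathcal S)=\sup_i\ \sum_{w:\,w_a=i}\ \sup_{x\in\mathcal S\text{ with itinerary }w}\ \prod_{a<k<b}\varphi^a_k(x).
\]
By \eqref{eq:dens}, the orbits of $\mathcal S$ that start on a given scatterer have measure $O(W(\mathcal S))$. By Lemma \ref{lem:phi}(i) and (ii), for $a<t<b$,
\begin{equation}\label{eq:sub}
\prod_{a<k<b}\varphi^a_k\ \lesssim\ \Big(\prod_{a<k<t}\varphi^a_k\Big)\,c_t\,\Big(\prod_{t<k<b}\varphi^t_k\Big).
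\end{equation}
Thus $W$ is submultiplicative under concatenation, up to a constant. It gains a factor $\gamma$ if $c_t<\gamma$ at the junction. Let $Z_n$ be the supremum over $\omega$ of the weight of all orbits with $n$ flights. Then $Z_n\le C^n$.

\emph{Step 2: disjoint boxes.} Let $\gamma$ be small and $b-a\le1/\gamma$. Suppose that all cosines of the orbits in $\mathcal S$ are at least $\gamma$. For each itinerary $w$, choose $x_w\in\mathcal S$ attaining half of the supremum. The \emph{box} of $w$ consists of the chains with itinerary $w$ whose endpoints lie on the boundaries, within $\gamma^6$ of those of $x_w$.

By Lemma \ref{lem:comp}, these chains are within $C\gamma^{5/2}$ of $x_w$. So they are reflecting, with cosines at least $\gamma/2$. By Lemma \ref{lem:phi}(iii), their products $\prod\varphi^a_k$ are comparable to that of $x_w$. By \eqref{eq:dens}, their states at any time $t\in[a,b)$ fill a set of measure at least a constant times $\gamma^{K}\prod\varphi^a_k(x_w)$, where $K=12d$.

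These sets are disjoint for different $w$. Otherwise two chains share their state at time $t$, and coincide until their itineraries first differ, forward or backward in time. At that point one ray meets two scatterers $O'$ and $O$, in this order, with cosines at least $\gamma/2$. The chain that continues to $O$ penetrates $O'$ to a depth of order at least $\gamma^2$. The orbit at the centre of its box is within $C\gamma^{5/2}$ of it, so it also crosses $O'$. This is impossible. Consequently
\begin{equation}\label{eq:box}
W(\mathcal S)\lesssim\gamma^{-K}\sup_i\nu\{\text{states at time $t$ of the boxes that start on }O_i\}.
\end{equation}

\emph{Step 3: subexponential growth.} Either an orbit with $n$ flights has an interior cosine below $\gamma$, or Step 2 applies to it once its first and last flights are removed. For $\gamma=e^{-\delta n}$ and large $n$, \eqref{eq:sub} and \eqref{eq:box} give
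\[
Z_n\lesssim\gamma^{-K}+\gamma\sum_{0<t<n}Z_tZ_{n-t}.
\]
If $P=\limsup n^{-1}\log Z_n$ were positive, this would give $P\le\max(K\delta,P-\delta)$ for every $\delta>0$, which is absurd. Hence $Z_n\le C_\varepsilon e^{\varepsilon n}$ for every $\varepsilon>0$.

\emph{Step 4: bad blocks.} Fix $\beta>0$ with $4K\beta<\log(1/\theta)$. Let $\mathcal A_\ell$ be the set of orbits on $[-\ell,\ell]$ with $z_0<e^{-\beta\ell}$. Take $\gamma=e^{-\delta\ell}$, with $\delta>0$ so small that $2(K+1)\delta<\beta$. By Step 3, the orbits in $\mathcal A_\ell$ with an interior cosine below $\gamma$ have weight $O(e^{-\delta\ell/2})$.

The other orbits in $\mathcal A_\ell$ have $\md_0<e^{-\beta\ell}$. Remove their first and last flights and use \eqref{eq:box} with $t=0$. By Lemma \ref{lem:comp}, the flight at time $0$ of a chain in one of the boxes lies on a line within $C(e^{-\beta\ell}+\vartheta^\ell/\gamma)$ of tangency to a nearby scatterer. Their weight is therefore
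\[
O\big(\gamma^{-K}\ell^d(e^{-\beta\ell}+\vartheta^\ell/\gamma)\big).
\]
Thus $W(\mathcal A_\ell)\le e^{-\beta'\ell}$ for some $\beta'>0$ and all large $\ell$.

Let $L$ be a large integer, to be fixed in Step 5, and put $G=\{\varrho\ge\theta^L\}$. A \emph{cylinder} is the set of points with a given itinerary on $[-L,L]$. There are at most $C_1^{2L}$ cylinders in each $M_j$. Call a cylinder \emph{poor} if its intersection with $G$ has measure less than $\theta^LC_1^{-2L}$. By \eqref{eq:small}, the poor cylinders in $M_j$ have total measure $O(\theta^L)$.

Let $G^*$ be the union of the intersections of $G$ with the cylinders that are not poor. These intersections are the pieces. By Lemma \ref{lem:glue}(i) with $\ell=L+|k|$, two points of one piece form a pair in $\mathcal D_j$, with $\varrho\ge\theta^L/4$ at $y$ and $y'$. Proposition \ref{prop:swap}(ii) then provides $\eta_0$.

Let $\mathcal A'_L$ be the set of orbits on $[-L,L]$ whose cylinder is poor and whose $c_k^2$ and $\md_k$ are all at least $\gamma=e^{-2\beta L}$. By \eqref{eq:crit}, their boxes consist of orbits, which lie in the same poor cylinders. So \eqref{eq:box} gives $W(\mathcal A'_L)\lesssim e^{2K\beta L}L^d\theta^L$. Decreasing $\beta'$, we have $W(\mathcal A'_L)\le e^{-\beta'L}$ for all large $L$.

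\emph{Step 5: covering.} Suppose that $F^tx\notin G^*$. If $z_k<e^{-\beta(L+|k-t|)}$ for some $k$, put $\ell=L+|k-t|$. Then the orbit on $[k-\ell,k+\ell]$ is a shift of an element of $\mathcal A_\ell$. If there is no such $k$, then $F^tx\in G$, and the orbit on $[t-L,t+L]$ is a shift of an element of $\mathcal A'_L$. In both cases $t$ lies in a bad block of half-length $\ell\ge L$. The bad blocks of half-length $\ell$ have weight at most $2e^{-\beta'\ell}$.

Assume that this happens for all $0\le t<n$, with $n>L$. By \eqref{eq:small}, the points for which one of these blocks has $\ell\ge n$ have measure $O(e^{-\beta n/2})$. For the other points, all the blocks lie in $[-2n,3n]$. Vitali's covering lemma selects disjoint blocks with $\sum\ell\ge n/9$.

Cut the orbit on $[-2n,3n]$ at the ends of the selected blocks, and bound the gaps by Step 3. Write $e^{-\beta'\sum\ell}\le e^{-\beta'n/18}\prod e^{-\beta'\ell/2}$, and sum over the centres and lengths of the blocks. The measure of these points is at most
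\[
C_\varepsilon\,n^d\,e^{5\varepsilon n}e^{-\beta'n/18}\Big(1+C_\varepsilon\sum_{\ell\ge L}e^{-\beta'\ell/2}\Big)^{5n+1}.
\]
Take $\varepsilon=\beta'/200$ and then $L$ large. The bound is exponentially small in $n$.
\end{proof}

\subsection{Almost invariant functions}\label{sec:const}

\begin{lemma}\label{lem:const}
For every $\varepsilon>0$ there are $\eta>0$ and $R<\infty$ with the following property. If $g:M\to[0,1]$ satisfies
\[
\sum_{|p_j-p_i|\le R}\Big(\int_{M_j}|\nabla g|\,d\nu+\int|g(x)-g(x')|\,d\Pi_j\Big)\le\eta,
\]
then $\int_{N_i}|g-t|\,d\nu\le\varepsilon$ for some constant $t$.
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples $(\omega_n,g_n)$ with $p_i=0$, $R=n$ and $\eta=1/n$. By Assumption \ref{ass:geo} we may assume that the scatterers converge locally in $C^2$ to a configuration $\omega$ satisfying the same assumption. Use the Gauss map to identify every $M_j$ with the set of pairs of unit vectors having positive scalar product. The densities of the measures $\nu$ then converge uniformly, and the collision maps converge almost everywhere.

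\emph{Step 1: bounded variation.} Fix $j$, $\gamma$ and $r$. By Lemma \ref{lem:glue}(ii), Proposition \ref{prop:swap}(ii) and \eqref{eq:small},
\[
\limsup_{n}\iint_{\{|x-x'|\le r,\ c\ge\gamma,\ c'\ge\gamma\}}|g_n(x)-g_n(x')|\,d\nu\,d\nu\le C_\gamma\,r\cdot r^{2d-2}.
\]
Mollify at scale $r$. On $\{c\ge2\gamma\}$, the mollification is within $O_\gamma(r)+o(1)$ of $g_n$ in $L^1$, and its gradient has $L^1$ norm $O_\gamma(1)+o(1)$. Hence a subsequence of $g_n$ converges in $L^1(M_j)$ for every $j$. The limit $g$ satisfies $g\circ F=g$. It has bounded variation on $U_j=M_j\cap\{c>c_*/2\}$, and the measure $\mu=|Dg|$ satisfies
\begin{equation}\label{eq:BV}
\mu(U_j)\lesssim1\quad\text{for all }j .
\end{equation}
It suffices to show that $g$ is constant.

\emph{Step 2: the derivative vanishes.} We use the Jacobi coordinates $(\xi,\zeta)\in v^\perp\times v^\perp$ on tangent vectors, as in \cite{SC}. A flight acts by $(\xi,\zeta)\mapsto(\xi+\tau\zeta,\zeta)$. A collision acts, up to an isometry, by $(\xi,\zeta)\mapsto(\xi,\zeta+\mathsf K\xi)$, where $\mathsf K\ge2\kappa c$ is symmetric. So $F$ preserves the canonical symplectic form $\Omega$. It strictly increases $\mathsf Q=\xi\cdot\zeta$ on nonzero vectors. At a strong collision it multiplies a positive value of $\mathsf Q$ by at least a fixed factor larger than $1$.

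On $\bigcup_jU_j$ write $Dg=\Omega(w,\cdot)\,\mu$, with $|w|\asymp1$. The lines tangent to a scatterer form a $C^1$ hypersurface. If the contact is at distance $s>0$ ahead, with normal $n$, its conormal is $(\xi,\zeta)\mapsto n\cdot(\xi+s\zeta)$. This covector corresponds under $\Omega$ to $\pm(-sn,n)$, on which $\mathsf Q=-s<0$. Pulling back by $F$ only decreases $\mathsf Q$. Hence the points whose forward trajectory has a tangency lie in countably many $C^1$ hypersurfaces, on whose conormals $\mathsf Q<0$.

The restriction of the derivative of a $BV$ function to a $C^1$ hypersurface is normal to that hypersurface \cite[Theorem 3.77]{AFP}. Therefore $\mu$-almost every point with $\mathsf Q(w)\ge0$ has no tangency in the future.

Suppose that these points have positive $\mu$-measure. Then there are $j$, $\delta>0$ and a set $E\subset U_j$ of such points, with $\mu(E)>0$ and $\mathsf Q(DF\,w)\ge\delta$ on $E$. For each $n$ there are $t\in[n,n+N_*)$ and $E'\subset E$ such that $\mu(E')\ge\mu(E)/N_*$ and $c_t\ge c_*$ on $E'$. Near $E'$, the map $F^t$ is a $C^1$ diffeomorphism that preserves $\nu$, $\Omega$ and $g$. Thus, for some $\alpha_1>0$,
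\[
\mu(F^tE')\asymp\int_{E'}|DF^tw|\,d\mu\gtrsim\sqrt\delta\,e^{\alpha_1n}\mu(E).
\]
But $F^tE'$ is contained in $O(n^d)$ of the sets $U_l$. For large $n$ this contradicts \eqref{eq:BV}. The points with $\mathsf Q(w)\le0$ are excluded in the same way, using $F^{-1}$. Hence $\mu=0$, and $g$ is constant on each connected set $U_j$.

\emph{Step 3: the constants agree.} Suppose that two scatterers carry different constants. If the shortest segment between them meets no third scatterer, it is an orbit of period two with $c=1$. The invariance of $g$ near this orbit is then a contradiction. Otherwise the third scatterer has a constant different from that of one of the two, and the distance for this new pair is smaller by at least $\kappa$. The process stops after finitely many steps, so all the constants agree. Every orbit visits $\bigcup_jU_j$, and therefore $g$ is constant.
\end{proof}

\appendix
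\section{Computational details for the density \eqref{eq:dens}}\label{app}

Fix an itinerary. Summing \eqref{eq:mono} shows that two reflecting chains with the same endpoints coincide. The Hessian of the length in the interior points of a chain on $[a,k+1]$ is the positive definite form in \eqref{eq:schur}. So a reflecting chain depends in a $C^1$ way on its endpoints. Conversely, it is determined by its itinerary and its state at any one time.

Let $\mathcal L_{a,k}(q_a,q_k)$ be the length of the chain on $[a,k]$. The tangential part of $v_a$ is $-\partial_{q_a}\mathcal L_{a,k}$, and the projection of the hemisphere onto the tangent plane has Jacobian $c_a$. Hence
\[
d\nu(q_a,v_a)=D_{a,k}\,dq_a\,dq_k,\qquad D_{a,k}=|\det\partial_{q_a}\partial_{q_k}\mathcal L_{a,k}| .
\]
For a single flight, the mixed derivative is $(\xi,\xi')\mapsto-P_k\xi\cdot P_k\xi'/\tau_k$. Its determinant has modulus $c_kc_{k+1}\tau_k^{1-d}$.

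Now $\mathcal L_{a,k+1}$ is the critical value in $q_k$ of $\mathcal L_{a,k}+|q_{k+1}-q_k|$, and the Hessian of this function is $\mathsf S^a_k$. Differentiating the critical point equation gives
\[
D_{a,k+1}=D_{a,k}\,\frac{c_kc_{k+1}\tau_k^{1-d}}{\det\mathsf S^a_k}.
\]
Induction on $k$ yields \eqref{eq:dens} for $t=a$. Flying to a prescribed scatterer and reflecting from it preserves $\nu$, so the formula holds for every $t$.

\end{document}
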